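\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sq}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Bounded Pad\'e Blocks for Fuchsian Equations]{The Laguerre Method without a Riccati Equation: Bounded Pad\'e Blocks for Fuchsian Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Laguerre-Hahn class, the Riccati equation bounds the degrees of the partial quotients of the Stieltjes function. We prove that these degrees are bounded for every non-rational solution, or quotient of solutions, of a Fuchsian equation of any order with real exponents. Thus the Roth-type theorem of the Chudnovskys and Osgood holds with $\varepsilon=0$ for these functions, and in particular for all $G$-functions. The diagonal Pad\'e approximants also have a bounded number of spurious poles. No assumption is made on the position of the singular points, and the local monodromy may have infinite order. The proof replaces the Riccati equation by a holomorphic motion, over a region of size $\log n$ in the logarithmic covering of a singular point.
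\end{abstract}

\maketitle

\section{Introduction}
\subsection{Pad\'e Approximation and Differential Equations}

Let
\begin{equation}\label{eq:f}
 f(z)=\sum_{k\ge0}\frac{w_k}{z^{k+1}}
\end{equation}
be a Stieltjes function which is not rational. It has a continued fraction with polynomial partial quotients. The convergents $p/q$ are the diagonal Pad\'e approximants of $f$, and their denominators are the orthogonal polynomials. The degrees of the denominators are exactly the integers $n$ for which the Hankel determinant $\Delta_n=\det[w_{j+k}]_{j,k=0}^{n-1}$ is non-zero. If $\deg q=n$ and the next partial quotient has degree $k$, then
\[
 \ord_\infty(f-p/q)=2n+k .
\]
So one number measures the quality of the approximation, the size of a block in the Pad\'e table, and the length of a run of vanishing Hankel determinants.

Suppose that $f$ belongs to the Laguerre-Hahn class \cite{Mag}, that is, $Af'=Bf^2+Cf+D$ with polynomial coefficients. Laguerre's method \cite{Lag} shows that the polynomial
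\begin{equation}\label{eq:Theta0}
 \Theta=A(qp'-pq')-Bp^2-Cpq-Dq^2
\end{equation}
has degree at most $\mathrm{const}-k$. Rebocho and Witte \cite{RW} build Lax pairs on this bound, and in their main example the zero of $\Theta$ is a sixth Painlev\'e transcendent. The same computation shows that $k$ is bounded; see \cite{Kol,Sch}.

Most Stieltjes functions defined by linear differential equations satisfy no Riccati equation. Kolchin \cite{Kol} asked how well solutions of differential equations can be approximated by rational functions. For linear equations, D.~and G.~Chudnovsky \cite{CC} and Osgood \cite{Osg} proved the analogue of Roth's theorem,
\begin{equation}\label{eq:Roth}
 \ord_\infty(f-p/q)\le(2+\varepsilon)\deg q+C(f,\varepsilon).
\end{equation}
For multivalued functions with finitely many singular points, Stahl \cite{St97} proved that the convergents tend to $f$ in capacity in an extremal domain. Their poles inside this domain which do not correspond to poles of $f$ are called spurious. These theorems allow $o(n)$ both for the size of the blocks and for the number of spurious poles.

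For algebraic functions, the boundedness of these two quantities is the subject of the conjectures of Gonchar and the Chudnovskys and of Stahl; see \cite{AY22,St98}. The closest results to ours are those of Aptekarev and Yattselev \cite{AY15,AY22}, obtained by Riemann-Hilbert analysis. They concern branch points in general position at which $f$ has the two-term form $h_1(z)(z-a)^\alpha+h_2(z)$ or $h_1(z)\log(z-a)+h_2(z)$. Here we treat arbitrary configurations of regular singular points with real exponents.

Section \ref{sec:2} develops a form of Laguerre's method for arbitrary families of holomorphic functions. Section \ref{sec:3} applies it to the convergents. Section \ref{sec:4} describes what is left open.

\subsection{Main Results}

Consider linear differential equations with polynomial coefficients whose finite singular points are all regular, with real exponents. Let $\mathcal F$ be the set of functions meromorphic at $\infty$ which are quotients of two solutions of such an equation. Sums and products of such solutions are again such solutions, so $\mathcal F$ is a field containing $\C(z)$.

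For a non-rational $f\in\mathcal F$ we denote by $D\ni\infty$ Stahl's extremal domain, and by $g$ its Green function with pole at $\infty$ (see Section \ref{sec:2.1}).

\begin{theorem}\label{thm:main}
Let $f\in\mathcal F$ be of the form \eqref{eq:f} and not rational. There is a constant $C_f$ with the following properties.
\begin{enumerate}
\item[(a)] The partial quotients of $f$ have degree at most $C_f$. Equivalently,
\[
 \ord_\infty(f-p/q)\le 2\deg q+C_f\qquad\text{for all }p,q\in\C[z],\ q\neq0 .
\]
\item[(b)] Let $E\subset D$ be compact. For all but finitely many convergents, the number of poles of $p/q$ in $E$ plus the number of zeros of $f-p/q$ in $E\setminus\{\infty\}$, with multiplicities, is at most $C_f$.
\item[(c)] Every infinite sequence of distinct convergents has a subsequence along which
\[
 |f-p/q|\le\exp\bigl(-2ng+O(\log^3n)\bigr),\qquad n=\deg q,
\]
locally uniformly in $D$ with at most $C_f$ points removed.
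\end{enumerate}
\end{theorem}

By the theorems of the Chudnovskys and Katz, a $G$-function satisfies a Fuchsian equation with rational exponents \cite{DGS}. This gives the following consequence.

\begin{corollary}
Let $\sum w_kt^k$ be a $G$-function which is not rational. Then the runs of consecutive zeros in its sequence of Hankel determinants have bounded length.
\end{corollary}

\begin{remark}
The field $\mathcal F$ contains the Stieltjes function of the weight $x^\alpha(1-x)^\beta(x-t)^\mu$ and its M\"obius transform studied in \cite{RW}. It also contains the Stieltjes function of every complex linear combination of such weights, the series ${}_{k+1}F_k(1/z)$ with real parameters, the polylogarithms $\mathrm{Li}_k(1/z)$, the algebraic Laurent series, and all rational expressions in these.
\end{remark}

The plan of the proof is as follows. If $q(qf-p)$ has many zeros in $D$, then it must grow quickly towards one of finitely many points of $\partial D$. Near that point $f$ may have infinitely many branches, which may meet each other. We pass to the logarithmic covering, keep about $\log n$ branches, and construct a substitute for \eqref{eq:Theta0}. Its maximum principle excludes such growth.

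Holomorphic motions were used for moving targets in Nevanlinna theory by Yamanoi \cite{Yam}. The function $V$ of Section \ref{sec:3.4} is modelled on the potential-theoretic second main theorem of Eremenko and Sodin \cite{ES}.

\section{The Laguerre Method for Families of Branches}\label{sec:2}

\subsection{The extremal domain and the branches of $f$}\label{sec:2.1}

Let $\tau=x+iy$. Let $\mathcal K$ be the quotient field of the ring of finite sums $\sum e^{\alpha\tau}\tau^kh(e^\tau)$, where $\alpha\in\mathbb R$, $k\in\Z_{\ge0}$ and $h$ is holomorphic at $0$. Dividing by the leading term of the denominator, we see that each non-zero $b\in\mathcal K$ has a unique, non-empty asymptotic expansion
\begin{equation}\label{eq:exp}
 b(\tau)\sim\sum_{i\ge0}e^{\alpha_i\tau}P_i(\tau),\qquad x\to-\infty,\quad |y|\le|x| .
\end{equation}
Here the $P_i$ are non-zero rational functions, and $\alpha_0<\alpha_1<\cdots$ is a finite or unbounded sequence in a finitely generated subgroup of $\mathbb R$. If $f\in\mathcal F$ and $\xi$ is a local coordinate at a finite point, then every branch of $f$ there belongs to $\mathcal K$ as a function of $\log\xi$. In particular, a single-valued isolated singularity is at most a pole. So a non-rational $f\in\mathcal F$ is multivalued.

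We use the following results of Stahl \cite{St85,St12}; see also \cite[Sections 2.1 and 3]{AY15}. There is a domain $D\ni\infty$ in which $f$ is single-valued and meromorphic and whose complement $K$ has minimal capacity. The set $K$ is a finite union of analytic arcs, and $(\partial g/\partial z)^2$ is a rational function with at most simple poles. By minimality, the continuations $f_+$ and $f_-$ of $f$ from the two sides of an arc are different. We put $g=0$ on $K$.

Integrating $\partial g/\partial z$, we find at each point $a\in K$ a coordinate $\xi$ in which $g=|\operatorname{Im}\xi^{m_0/2}|$, with an integer $m_0\ge1$. Let $\Sigma\subset K$ consist of the points with $m_0\ne2$, the singular points of the equation on $K$, and the points where $f_+$ or $f_-$ has a pole or $f_+=f_-$. By \eqref{eq:exp}, this non-empty set is finite.

At $a\in\Sigma$ write $\xi=e^{N\tau}$. Choose the integer $N$ so that every exponent in the expansions of the branches of $f$ is an integer or irrational. With $m=Nm_0$ we have
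\begin{equation}\label{eq:g}
 g=e^{mx/2}\,|\sin(my/2)| .
\end{equation}
The strips $Y_j=\{2\pi j/m<y<2\pi(j+1)/m\}$, $j\in\Z$, lie over $D$ when $-x$ is large. Let $f_j\in\mathcal K$ be the continuation of $f$ from $Y_j$. Then
\begin{equation}\label{eq:shift}
 f_{j+m}(\tau)=f_j(\tau-2\pi i),\qquad f_{j+1}\ne f_j .
\end{equation}

There are three kinds of branches. We call $f_j$ \emph{invariant} if all terms of its expansion have the form $ce^{l\tau}$ with $l\in\Z$. It is then a meromorphic function of $e^\tau$ at $0$. Otherwise
\[
 f_j\sim T+e^{\alpha\tau}P(\tau)+\cdots,
\]
where $T$ is a Laurent polynomial in $e^\tau$ with exponents less than $\alpha$, and $e^{\alpha\tau}P$ is the first term not of that form. If $\alpha\in\Z$, so that $P$ is not constant, we call $f_j$ \emph{logarithmic}. If $\alpha$ is irrational, we call $f_j$ \emph{irrational}. In this last case write $P\sim c_j\tau^k$ and $\m=e^{\alpha\tau}\tau^k$, and call $(T,\m)$ the \emph{type} of $f_j$. The branch $f_{j+m}$ has the same type, and $c_{j+m}=e^{-2\pi i\alpha}c_j$.

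\subsection{The Laguerre Method}

Fix a real number $x_2$ and $\varrho\ge1$, and put
\[
 \Sq(s)=\{|x-x_2|<s\varrho,\ |y|<s\varrho\}.
\]
A \emph{motion} over $\Sq(s)$ is a family of holomorphic functions on $\Sq(s)$, called leaves, whose graphs partition $\Sq(s)\times\C$. Its \emph{velocity} $v(\tau,w)$ is the slope of the leaf through $(\tau,w)$. By S\l odkowski's theorem \cite{Slo}, every family of holomorphic functions on a square with pairwise disjoint graphs is part of a motion.

The equation $w'=v(\tau,w)$ will replace the Riccati equation. For holomorphic $p$ and $q\not\equiv0$, the counterpart of \eqref{eq:Theta0} is
\begin{equation}\label{eq:Theta}
 \Theta_v=qp'-pq'-q^2\,v(\tau,p/q).
\end{equation}
The constants in the next two lemmas are absolute.

\begin{lemma}\label{lem:motion}
Let $s\in\{6,7\}$, $\tau_0\in\Sq(5)$ and $\omega_0,\lambda\in\C$. Let $\E$ be a family of holomorphic functions on $\Sq(s+1)$ with disjoint graphs, whose set of values $\E(\tau_0)$ is closed and non-empty. Then $\E$ is part of a motion over $\Sq(s)$ with
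\[
 |v(\tau_0,\omega_0)-\lambda|\ge c\,\varrho^{-1}\dist(\omega_0,\E(\tau_0)).
\]
\end{lemma}
\begin{proof}
We may assume $\omega_0\notin\E(\tau_0)$. Extend $\E$ to a motion over $\Sq(s+1)$, and let $\ell$ be the leaf through $(\tau_0,\omega_0)$. Let $b_*\in\E$ be nearest to $\ell$ at $\tau_0$. For $b\in\E\setminus\{b_*\}$, the function $(\ell-b_*)/(\ell-b)$ omits $0$ and $1$ and has modulus at most $1$ at $\tau_0$. By Schottky's theorem it is bounded on $\Sq(s)$ by an absolute constant. Hence, for small $c$, neither of the functions
\[
 \ell\pm c\varrho^{-1}(\tau-\tau_0)(\ell-b_*)
\]
meets a member of $\E$ over $\Sq(s)$. One of them has the required slope at $\tau_0$. Add it to $\E$ and extend again.
\end{proof}

\begin{lemma}\label{lem:laguerre}
\emph{(a)} Let $b\ne b_1$ be leaves of a motion over $\Sq(6)$, and put $F=(w-b)/(b_1-b)$. Over $\Sq(5)$,
\[
 |v-b'-F\,(b_1'-b')|\le C|w-b|\bigl(1+\bigl|\log|F|\bigr|\bigr).
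\]
\emph{(b)} Let $Q\subset\Sq(5)$ be a closed rectangle. Let $\Theta$ be a function on $Q$ which coincides near each point with $\Theta_v$ for some motion over $\Sq(6)$. Then $\Theta=He^{\sigma}$, where $H$ is continuous on $Q$ and holomorphic inside, and $|\sigma|\le C$.
\end{lemma}
\begin{proof}
(a) Along any third leaf, $F$ omits $0$ and $1$. The sharp form of Landau's theorem \cite{Hem} gives $|F'|\le C\varrho^{-1}|F|(1+|\log|F||)$, which is the assertion.

(b) Suppose first that the motion is smooth. The leaves are holomorphic, so $v_{\bar\tau}+\bar v\,v_{\bar w}=0$. With $r=p/q$ it follows that, away from the zeros of $q$,
\[
 \bar\partial\Theta_v=-q^2\,v_{\bar w}\,\overline{(r'-v)} .
\]
The map along the leaves from the fibre over $\tau$ to the fibre over $\tau+h$ has Beltrami coefficient $hv_{\bar w}+o(h)$. This coefficient is holomorphic in $h$ and of modulus less than $1$. By the Schwarz lemma, $|v_{\bar w}|\le1/\varrho$ over $\Sq(5)$. Thus
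\begin{equation}\label{eq:dbar}
 |\bar\partial\Theta_v|\le|\Theta_v|/\varrho .
\end{equation}

For a general motion, the maps $\phi_\tau$ along the leaves from a fixed fibre are quasiconformal. Their Beltrami coefficients form a holomorphic map into the unit ball of $L^\infty(\C)$ \cite{BR}. Mollify these coefficients in the fibre variable, and solve the Beltrami equation with the same values as $\phi_\tau$ at $0,1,\infty$. By \cite{AB} this gives smooth motions converging locally uniformly to the given one. The velocities converge too, by Cauchy's formula. So \eqref{eq:dbar} holds for the distributional derivative. By (a), $\Theta_v$ is continuous at the zeros of $q$, and these isolated points are removable.

Since \eqref{eq:dbar} is local, $\bar\partial\Theta=\beta\Theta$ inside $Q$ with $|\beta|\le1/\varrho$. Let $\sigma$ be the Cauchy transform of $\beta$. Then $|\sigma|\le C$ and $\bar\partial(\Theta e^{-\sigma})=0$, as in the classical similarity principle.
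\end{proof}

\subsection{Two Lemmas on Subharmonic Functions}

The first lemma is the usual gluing by maxima.

\begin{lemma}\label{lem:glue}
Let $u_i$ be subharmonic on finitely many discs $B_i$ with centres $z_i$ and radii $\rho_i$. Suppose that $u_i\le u_j+A$ on $B_i\cap B_j$ for all $i,j$. On the union of the concentric discs of radii $\rho_i/2$ there is a function $u$ with $u_i\le u\le u_i+3A$ on $B_i$ and
\[
 \Delta u\ge-8A\max\{\rho_i^{-2}:z\in\overline{B_i}\}.
\]
\end{lemma}
\begin{proof}
Take the maximum of $u_i+2A(1-|z-z_i|^2/\rho_i^2)$ over the discs containing $z$. Near a point of $\partial B_i$, the $i$-th function is dominated by another one.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $h$ be continuous and subharmonic on a disc of radius $s$, with $0\le h\le A$. If $\{h>0\}$ contains no closed vertical segment of length $2\pi$, then $h\le CAe^{-cs}$ at the centre, with absolute $c,C>0$.
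\end{lemma}
\begin{proof}
In any subdisc of radius $10$, the horizontal projection of the zero set of $h$ contains an interval of length $10$. So that zero set has capacity at least $5/2$. By the standard estimate of harmonic measure by capacity, $h$ at the centre of the subdisc is at most $\theta$ times its supremum on the concentric disc of radius $20$, with an absolute $\theta<1$. Now iterate.
\end{proof}

\section{The Convergents of a Function in $\mathcal F$}\label{sec:3}

The function $f$ has finitely many poles in $D$, by \eqref{eq:exp}. Let $h_0$ be a polynomial of degree $k_0$ which cancels them, and let $h_1$ be the polynomial part of $h_0f$. We replace $f$ by $h_0f-h_1$ and $p$ by $h_0p-h_1q$. This multiplies $qf-p$ by $h_0$ and preserves the description of $K$, $g$ and the branches in Section \ref{sec:2.1}. So from now on $f$ is holomorphic in $D$, and $p,q$ are polynomials with
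\begin{equation}\label{eq:pq}
 \deg q=n,\qquad R:=qf-p=O(z^{k_0-n})\quad(z\to\infty).
\end{equation}
We write
\[
 L=\log n,\qquad r=p/q,\qquad \|p,q\|=(|p|^2+|q|^2)^{1/2},
\]
and $R_\pm=qf_\pm-p$, $R_j=qf_j-p$.

The positive constants $c,C$ depend only on $f$ and on parameters $\eta,\delta,\varepsilon$ which will be fixed in terms of $f$. In particular they do not depend on the integer $\kappa$ or the compact set $E$ introduced below. Terms written $O(1)$, and the meaning of ``large $n$'', may depend on $\kappa$ and $E$.

\subsection{Global Estimates}

Put $d(z)=\min(1,\dist(z,\Sigma))$. We use two kinds of discs, with radii comparable to the values of $d$ on them. Near $\infty$ the coordinate is $1/z$.

An \emph{edge disc} is centred on $K\setminus\Sigma$ and is cut by $K$ into two halves. It is so small that $f_\pm$ are holomorphic on it, that
\begin{equation}\label{eq:poly}
 |f_+|+|f_-|+|f_+-f_-|^{-1}\le Cd^{-C},
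\end{equation}
and that the function $G$ equal to $\pm g$ on the two halves is harmonic.

An \emph{inner disc} lies in $D$, at a distance from $K$ at least a fixed multiple of $d$. On inner discs $|f|\le Cd^{-C}$, and near $a\in\Sigma$ the function $g$ is comparable to $e^{mx/2}$.

By \eqref{eq:exp} and \eqref{eq:g}, every compact subset of $\overline\C\setminus\Sigma$ is covered by finitely many such discs, even after their radii are halved.

The functions
\[
 \varphi=\log|q|-ng,\qquad \psi=\log|R|+(n-k_0)g
\]
are subharmonic in $D$, including $\infty$. On an edge disc, $\psi_\pm=\log|R_\pm|\pm nG$ are subharmonic.

\begin{lemma}\label{lem:global}
After multiplying $p$ and $q$ by a common constant, the following hold.
\begin{enumerate}
\item[(a)] $\varphi,\psi,\psi_\pm\le CL$ wherever $d\ge n^{-2}$.
\item[(b)] On each compact subset of $D$, the $L^1$ norms of $\varphi$ and $\psi$ are $O(L^3)$.
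\end{enumerate}
\end{lemma}
\begin{proof}
Cover $\{d\ge n^{-2}\}$ as above, and add the discs of radius $2n^{-2}$ about the points of $\Sigma$. Take the function $\max(\varphi,\psi)$ on inner discs, $\max(\psi_+,\psi_-)$ on edge discs, and $\log\|p,q\|$ on the added discs.

On overlaps these functions differ by at most $CL$. This follows from \eqref{eq:poly}, the identity $R_+-R_-=(f_+-f_-)q$, and the bound $ng\le C$ on the added discs. Lemma \ref{lem:glue} gives a function $u$ on the sphere, within $CL$ of each of them, with
\[
 \Delta u\ge-CL\,(d+n^{-2})^{-2}.
\]
Normalise $p,q$ so that $\sup u=0$. This gives (a).

The logarithmic potential of the negative part of $\Delta u$ is $O(L^3)$. By the Riesz representation on the sphere, $\sup u$ exceeds the mean of $u$ by at most $CL^3$. Hence $\int|u|\le CL^3$.

Consider a subharmonic function which is at most $CL$ on a fixed domain. If it is at least $-O(L^3)$ at some point of a fixed compact set, then its $L^1$ norm is $O(L^3)$ on every compact set. Call it \emph{large} in this case. By the previous paragraph, $\varphi$ or $\psi$ is large on the relatively compact subdomains of $D$.

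Now fix an edge disc. On its negative half, $\psi_-$ differs from $\psi$ by a bounded amount. On a fixed compact disc in its positive half we have $|R|e^{-ng}\le e^{-2cn}$, so $\max(\psi_-,-cn)$ differs there from $\max(\varphi,-cn)$ by a bounded amount. Thus each of $\varphi$ and $\psi$ is large if and only if $\psi_-$ is. So both are large.
\end{proof}

\subsection{Reduction to a Singular Point}

Let $0<\varepsilon<1/2$. At each $a\in\Sigma$ define $x_1<x_2$ by
\[
 ne^{mx_1/2}=n^{\varepsilon/2},\qquad ne^{mx_2/2}=n^{\varepsilon}.
\]
Then $x_2=-2(1-\varepsilon)L/m$ and $x_2-x_1=\varepsilon L/m$. By Lemma \ref{lem:global}(a) and the maximum principle,
\begin{equation}\label{eq:crude}
 \log\|p,q\|\le Cn^\varepsilon\qquad(x\le x_2+5).
\end{equation}
Fix $a_0\in\Sigma$. For compact $E\subset D$, let $\nu(E)$ be the number of zeros in $E$ of $qR/(z-a_0)^{k_0}$. This function is holomorphic in $D$.

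\begin{proposition}\label{prop:reduction}
Fix $E$ and an integer $\kappa\ge1$. Suppose that $n$ is large and $\nu(E)\ge\kappa|\Sigma|+k_0$. Then the following hold at some $a\in\Sigma$.
\begin{enumerate}
\item[(i)] There is a point $\tau_1$ in a strip $Y_j$, with $|\operatorname{Re}\tau_1-x_1|\le1$ and $|\operatorname{Im}\tau_1|\le\pi$, such that
\[
 t_1:=\log|qR_j|(\tau_1)\ge-L^4 .
\]
Moreover $|r-f_j|\le\exp(-n^{\varepsilon/5})$ on the horizontal segment from $\tau_1$ to the line $x=x_2$.
\item[(ii)] Put $t_2=t_1-\kappa\varepsilon L/m$. For every $\tau$ with $|x-x_2|\le1$ there is an index $l$ such that $\tau\in\overline{Y_{l-1}\cup Y_l\cup Y_{l+1}}$ and
\[
 \log\bigl(\|p,q\|\,|R_l|\bigr)(\tau)\le t_2+CL .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\kappa|\Sigma|+k_0$ of the zeros, call them $z_i$, and put
\[
 \Pi(z)=\prod_{a\in\Sigma}(z-a)^\kappa\prod_{z_i\ne\infty}\frac{1+|z_i|}{z-z_i}.
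\]
Then $qR\Pi$ is holomorphic in $D$. Near $a\in\Sigma$ we have $\log|\Pi|=\kappa Nx+O(1)$.

Remove from the sphere the neighbourhoods $\{x<x_1-4\}$ of the points of $\Sigma$. Cover the rest by inner and edge discs, the edge discs staying away from $E$. Put
\[
 U=qR\ \text{ on inner discs},\qquad U=\frac{R_+R_-}{f_+-f_-}\ \text{ on edge discs}.
\]
On either half of an edge disc, the moduli of these two expressions differ by at most
\begin{equation}\label{eq:diff}
 |R|^2/|f_+-f_-|\le n^Ce^{-2ng}.
\end{equation}
On the inner discs, $ng$ is at least a fixed multiple of $n^{\varepsilon/2}$. So the subharmonic functions $\max(\log|U\Pi|,-n^{\varepsilon/4})$ differ by at most $1/n$ on overlaps. Glue them by Lemma \ref{lem:glue}. The negative part of the resulting Laplacian has Green potential $O(L^2/n)$. Subtracting this potential, we obtain a subharmonic function
\[
 u=\max(\log|U\Pi|,-n^{\varepsilon/4})+O(1).
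\]
By Lemma \ref{lem:global}, $u\le CL$ near $K$, and $u\ge-CL^3$ at some point of a fixed disc in $D$.

Let $M$ be the maximum of $u$ on the union of the curves $x=x_1$, and let $a$ be a point of $\Sigma$ around which it is attained. By the maximum principle $u\le M$ outside these curves. In particular $M\ge-CL^3$.

Near $a$, the maximum of $u$ over $y$ is a convex function of $x$. It is at most $CL$, and equals $M$ at $x_1$. Hence it is at least $-CL^4$ on $[x_1-1,x_2+1]$. Apply Cartan's lemma on each of $O(L)$ annuli of unit length. We get $u\ge-L^6$ for $x_1-1\le x\le x_2$, outside discs of total radius $O(L/n)$ per period.

Call a height $y$ \emph{good} if its horizontal line misses these discs and $|\sin(my/2)|\ge n^{-\varepsilon/4}$. The other heights have measure $O(n^{-\varepsilon/4})$ per period. Apply the sub-mean value inequality on the unit disc about a point with $x=x_1$ and $u=M$. It yields a point $\tau_1$ of good height with $u(\tau_1)\ge M-1$. By periodicity we may take $|\operatorname{Im}\tau_1|\le\pi$.

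On the segment in (i) we have $ng\ge cn^{\varepsilon/4}$. So \eqref{eq:diff} gives $|qR_j|\ge e^{-2L^6}$ there, and
\[
 t_1\ge M-\kappa Nx_1-O(1).
\]
Since $|r-f_j|=|R_j|^2/|qR_j|$ and $|R_j|\le n^Ce^{-ng}$, we obtain (i).

For $|x-x_2|\le1$, the inequality $u\le M$ gives
\[
 \log|U|\le M-\kappa Nx_2+O(1)\le t_2+O(1).
\]
On an edge disc, $\|p,q\|\min|R_\pm|\le n^C|U|$. On an inner disc, $\|p,q\|\,|R|\le n^C(|U|+|R|^2)$, and $|R|^2\le e^{t_2}$. This proves (ii).
\end{proof}

\subsection{Separation of the Branches}

We work at a point $a\in\Sigma$. Choose $\eta>0$ so small that:
\begin{itemize}
\item $7\eta<|c_j|\,|1-e^{2\pi i\alpha}|$ for every irrational $f_j$;
\item $|c_i-c_j|>2\eta$ whenever $f_i$ and $f_j$ have the same type, $c_i\ne c_j$ and $|i-j|\le m+3$.
\end{itemize}
By \eqref{eq:shift} these are finitely many conditions. Put $\varrho=\delta L$, with $\delta>0$ small, and use the squares $\Sq(s)$ centred at $x_2$. Let $J$ be the set of $j$ such that $Y_j$ meets $\{|y|\le5\varrho\}$.

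A \emph{cluster} $\gamma$ is a maximal set of indices $j\in J$ of irrational branches with the same type $(T,\m)$ and the same constant $c_j=c_\gamma$. Its \emph{tube} is
\[
 \mathcal T_\gamma=\{(\tau,w):|(w-T)/\m-c_\gamma|<\eta\}.
\]
Different tubes of the same type can overlap, and their branches can meet. The next lemma says that nothing else goes wrong.

\begin{lemma}\label{lem:sep}
If $\delta$ is small and $n$ is large, the following hold over $\Sq(8)$ for $i,j\in J$.
\begin{enumerate}
\item[(a)] $|f_j|\le n^C$. If $f_j$ is irrational, then $|(f_j-T)/\m-c_j|<\eta/4$.
\item[(b)] A tube is at distance at least $n^{-C}$ from the tubes of other types, and from the invariant and logarithmic branches.
\item[(c)] If $f_i\ne f_j$, then $|f_i-f_j|\ge n^{-C}$, unless $i$ and $j$ lie in different clusters of the same type.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $f_j$ has the form $b(\tau-2\pi il)$, where $b$ is one of $f_0,\dots,f_{m-1}$ and $|l|=O(\delta|\tau|)$. Also $|\tau|$ is comparable to $L$. So \eqref{eq:exp} applies uniformly, and (a) follows.

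(b) Fix any $A>1$, and consider the annuli $A^{-1}\le|w-T|/|\m|\le A$. If $f_j$ is invariant or logarithmic, then $f_j-T$ is zero or has an integer leading exponent. Hence $|f_j-T|/|\m|$ tends uniformly to $0$ or $\infty$.

Suppose the annuli of two types $(T,\m)$ and $(\tilde T,\tilde\m)$ meet for arbitrarily large $n$. Then the two largest of $|T-\tilde T|$, $|\m|$, $|\tilde\m|$ are comparable. This forces $\m=\tilde\m$ and $T-\tilde T=o(\m)$, and therefore $T=\tilde T$. Taking $A$ large gives (b).

(c) After a translation we must bound $b(\tau-2\pi il)-\tilde b(\tau)$ from below, where $b,\tilde b$ are among $f_0,\dots,f_{m-1}$. For each fixed $l$ the bound follows from \eqref{eq:exp}. This settles the case where one branch is invariant. It also settles the case of a common cluster, since $l$ is then determined by $b$ and $\tilde b$. Different types are covered by (b).

By symmetry, it remains to treat a logarithmic $b\sim T+e^{\alpha\tau}P+\cdots$. If $b$ and $\tilde b$ differ in a term with exponent less than $\alpha$, then the leading term of the difference does not depend on $l$, and we are done. Otherwise the coefficient of $e^{\alpha\tau}$ in the difference is
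\[
 \bigl[P(\tau-2\pi il)-P(\tau)\bigr]+\bigl[P(\tau)-\tilde P(\tau)\bigr],
\]
with $\tilde P$ rational, possibly zero. Let $dP/d\tau\sim\beta\tau^{k-1}$ with $\beta\ne0$. The first bracket equals
\[
 -2\pi il\beta\tau^{k-1}\bigl(1+O(\delta)+o(1)\bigr).
\]
If $P-\tilde P$ has degree at least $k$, the second bracket dominates for small $\delta$. If not, the first dominates for all $l$ outside a fixed finite set. In both cases the coefficient has modulus at least $L^{-C}$. The later terms are $O(n^{-c}e^{\alpha x})$, uniformly in $l$.
\end{proof}

We fix $\eta$ and $\delta$ suitable for all points of $\Sigma$. They can be chosen independently of $\varepsilon$.

\subsection{The Local Inequality}\label{sec:3.4}

\begin{proposition}\label{prop:local}
Let $\varepsilon$ be a sufficiently small multiple of $\delta$. If the conclusions of Proposition \ref{prop:reduction} hold and $n$ is large, then $t_1\le t_2+CL$.
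\end{proposition}

\begin{proof}
\emph{Step 1: three rectangles.} Let $F$ be one of $p$, $q$ and $R_j$, $j\in J$. We claim that
\begin{equation}\label{eq:logder}
 |F'|\le n^C(|F|+e^{-n})
\end{equation}
on $\Sq(5)\cap\{x\le x_2\}$, outside discs whose total radius, summed over all $F$, is $o(1)$.

To see this, cover the region by $O(L^2)$ unit discs centred in it. If $|F|\le e^{-n}$ on the concentric disc of radius $2$, use Cauchy's estimate. Otherwise \eqref{eq:crude} and the Poisson-Jensen formula give $F'/F=\sum(\tau-\zeta_i)^{-1}+O(n)$ on the unit disc, with $O(n)$ zeros $\zeta_i$. Remove the discs of radius $n^{-2}$ about these zeros.

For $x_3\in(x_2-1,x_2)$ put $Q(s)=\{x_3-s\le x\le x_3,\ |y|\le s\}$, and
\[
 Q_1=Q(\varrho),\qquad Q_2=Q(\varrho'),\qquad Q_3=Q(4\varrho),\qquad 2\varrho<\varrho'<2\varrho+1 .
\]
We choose $x_3$ and $\varrho'$ so that \eqref{eq:logder} holds on all of $\partial Q_2$. The \emph{right side} of each rectangle is the side on the line $x=x_3$.

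\medskip
\emph{Step 2: the sets $\Omega_\gamma$ are disjoint.} Consider the components of the relatively open set $\{\tau\in Q_3:(\tau,r(\tau))\in\mathcal T_\gamma\}$. Let $\Omega_\gamma$ be the union of those which meet the right side in $\overline{Y_{j-1}\cup Y_j\cup Y_{j+1}}$ for some $j\in\gamma$.

Suppose that $\Omega_\gamma$ meets $\Omega_{\gamma'}$, with $\gamma\ne\gamma'$. By Lemma \ref{lem:sep}(b) the two clusters have the same type, and $|c_\gamma-c_{\gamma'}|<2\eta$. By the choice of $\eta$, their indices differ by more than $m+3$. So there is a path in $Q_3$ which joins two points of the right side more than $2\pi$ apart, and on which
\[
 |(r-T)/\m-c_\gamma|<3\eta .
\]
This path and its translate by $2\pi i$ lie in the half-plane $x\le x_3$, and their endpoints interlace on its boundary. Hence they meet, and the path contains two points $\tau$ and $\tau+2\pi i$.

Now $r-T$ has period $2\pi i$, whereas $\m(\tau+2\pi i)=(e^{2\pi i\alpha}+o(1))\,\m(\tau)$. It follows that $|c_\gamma|\,|1-e^{2\pi i\alpha}|\le6\eta+o(1)$. This contradicts the choice of $\eta$.

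\medskip
\emph{Step 3: the function $V$.} We count the constant $\infty$ as one more invariant branch. Put $R_b=qb-p$ for a finite branch $b$, and $R_\infty=q$. Let $\chi$ be the chordal distance, so that
\[
 \chi(r,b)=\frac{|R_b|}{\|p,q\|\sqrt{1+|b|^2}},\qquad \chi(r,\infty)=\frac{|q|}{\|p,q\|}.
\]
Among $\infty$ and the $f_j$, $j\in J$, call the invariant and logarithmic branches \emph{active} at every point of $Q_3$. Call a branch of the cluster $\gamma$ active at the points of $\Omega_\gamma$.

By Lemma \ref{lem:sep}, Step 2 and \eqref{eq:exp}, we can choose $\eta_0=n^{-C}$ with three properties:
\begin{itemize}
\item distinct branches active at the same point are at chordal distance more than $2\eta_0$ there;
\item the closed chordal $\eta_0$-neighbourhood of an irrational branch lies in its tube;
\item $\chi(b(\tau),b(\tau+2\pi i))>2\eta_0$ if $b$ is not invariant.
\end{itemize}
Let $Z_b$ be the set of points of $Q_3$ at which $b$ is active and $\chi(r,b)<\eta_0$. These sets are relatively open and pairwise disjoint. Put $S=2\log\|p,q\|$ and
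\[
 V=S+\log\bigl(\chi(r,b)/\eta_0\bigr)\ \text{ on }Z_b,\qquad V=S\ \text{ elsewhere in }Q_3 .
\]
The function $e^V$ is continuous. Let $t=V(\tau_0)$ be the maximum of $V$ on $Q_1$.

Since $\varepsilon<\delta/2$, the point $\tau_1$ lies in $Q_1$. The segment in Proposition \ref{prop:reduction}(i) shows that $\tau_1\in Z_{f_j}$. Hence
\begin{equation}\label{eq:t}
 t\ge t_1-CL .
\end{equation}
At a point of the right side, the branch $f_l$ of Proposition \ref{prop:reduction}(ii) is active whenever $\chi(r,f_l)<\eta_0$. Therefore
\begin{equation}\label{eq:right}
 V\le S+\log\bigl(\chi(r,f_l)/\eta_0\bigr)\le t_2+C_1L\qquad\text{on the right side of }Q_3 ,
\end{equation}
with a constant $C_1$. By \eqref{eq:t} we may assume that $t>t_2+C_1L$. Then \eqref{eq:right} shows that
\begin{equation}\label{eq:own}
 \text{a point of the right side at which $S>t$ lies in $Z_{f_l}$.}
\end{equation}

\medskip
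\emph{Step 4: $V\le t+CL$ on $Q_2$.} Let $\sigma$ be a point with
\[
 |\operatorname{Im}\sigma|\le\pi,\qquad x_3-3\varrho/4\le\operatorname{Re}\sigma\le x_3,\qquad S(\sigma)>t+1 .
\]
Since $V(\sigma)\le t$, it lies in some $Z_b$. Let $Z$ be the component of $Z_b\cap Q_1$ containing $\sigma$, and let $B$ be the disc of radius $\varrho/4$ about $\sigma$. We claim that at least one of the following holds:
\begin{enumerate}
\item[(A)] $Z\cap B$ contains a closed vertical segment of length $2\pi$;
\item[(B)] $Z\cap B$ contains a point of the right side at which $S>t$.
\end{enumerate}
Indeed, $S=V\le t$ on the relative boundary of $Z$ in $Q_1$. If (B) fails, the function equal to $(S-t)^+$ on $Z$ and to $0$ elsewhere is therefore continuous and subharmonic in $B$. It is at most $Cn^\varepsilon$, by \eqref{eq:crude} and \eqref{eq:t}. If (A) fails too, Lemma \ref{lem:thin} gives $1\le Cn^{\varepsilon-c\delta}$ with an absolute $c$. This is false for large $n$ once we fix $\varepsilon<c\delta$. The claim follows.

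In case (A) the branch $b$ is invariant, by the periodicity of $r$ and the third property of $\eta_0$.

Now let $\tau\in Q_2$ with $x\ge x_3-3\varrho/4$. Write $\tau=\sigma+2\pi ik$ with $k\in\Z$ and $|\operatorname{Im}\sigma|\le\pi$. If $S(\sigma)\le t+1$, then $V(\tau)\le S(\tau)\le t+1$. Otherwise the claim applies.

In case (A), $b$ is invariant, so $V(\tau)=V(\sigma)\le t$. In case (B), $b$ is the branch $f_l$ attached to that point of the right side, by \eqref{eq:own}. Join $\sigma$ to that point within $Z$, and translate the path by $2\pi ik$. The translate lies in $Q_3$, and $\chi(r,f_{l+km})<\eta_0$ on it. It ends on the right side, in the closure of $Y_{l+km}$ or of an adjacent strip. So $f_{l+km}$ is active at $\tau$, and again $V(\tau)=V(\sigma)\le t$.

It remains to treat $x<x_3-3\varrho/4$. If $S\le t+1$ on the line $x=x_3-\varrho/2$, then the maximum principle in the variable $e^\tau$ gives $V\le S\le t+1$ to its left.

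Otherwise apply the claim to a point $\sigma$ of this line. The disc $B$ misses the right side, so (A) holds. Thus $b$ is invariant, and
\[
 \log(\|p,q\|\,|R_b|)\le t+CL
\]
on a whole vertical line with $x\ge x_3-3\varrho/4$. As a function of $e^\tau$, $R_b$ has at most a pole of bounded order at $0$. By the maximum principle, the same bound, with a larger $C$, holds in $Q_2$ to the left of that line. Finally $V\le\log(\|p,q\|\,|R_b|)+CL$ everywhere, because $b$ is always active. This completes Step 4.

\medskip
\emph{Step 5: construction of $\Theta$.} Since $t>-\infty$, we have $q(\tau_0)\ne0$. Put $\omega_0=r(\tau_0)$ and $\lambda=r'(\tau_0)$. There are $O(L)$ clusters. So we can choose $\eta'\in(\eta/3,\eta/2)$ such that, at $\tau_0$, the point $\omega_0$ is at distance at least $n^{-C}$ from each of the circles
\[
 \Gamma_\gamma=\{T+\zeta\m:\ |\zeta-c_\gamma|=\eta'\}.
\]

Let $\E_0$ consist of the finite invariant and logarithmic branches $f_j$, $j\in J$, and of all the functions in the circles $\Gamma_\gamma$. By Lemma \ref{lem:sep}, distinct members of $\E_0$ have disjoint graphs over $\Sq(8)$. Lemma \ref{lem:motion} gives a motion over $\Sq(7)$, with velocity $v_0$.

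For each $\gamma$, let $\E_\gamma$ consist of the branches of $\gamma$ and of the leaves of this motion which lie on or outside $\Gamma_\gamma$. These graphs are disjoint by Lemma \ref{lem:sep}(a) and (c). Lemma \ref{lem:motion} gives a motion over $\Sq(6)$, with velocity $v_\gamma$. By Step 2 we may define
\[
 \Theta=\Theta_{v_\gamma}\ \text{ on }\Omega_\gamma,\qquad \Theta=\Theta_{v_0}\ \text{ elsewhere in }Q_3 .
\]
Near a relative boundary point of $\Omega_\gamma$, the value of $r$ is outside $\Gamma_\gamma$, where $v_\gamma=v_0$. So Lemma \ref{lem:laguerre}(b) applies to $\Theta$ on $Q_3$.

We bound $\Theta(\tau_0)=q^2(\lambda-v)$ from below. If $\tau_0\in\Omega_\gamma$ and $\omega_0$ is inside $\Gamma_\gamma$, use the estimate of Lemma \ref{lem:motion} for $\E_\gamma$. In all other cases the velocity in use at $(\tau_0,\omega_0)$ equals $v_0$, and we use the estimate for $\E_0$. Either way
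\[
 |\Theta(\tau_0)|\ge n^{-C}|q|^2(1+|\omega_0|)\min_b\chi(\omega_0,b)
 \ge n^{-C}e^{S}\chi(\omega_0,\infty)\min_b\chi(\omega_0,b).
\]
Here $b$ runs over the finite branches active at $\tau_0$, and an empty minimum is $1$. At most one active branch, including $\infty$, is within $\eta_0$ of $\omega_0$. Hence
\begin{equation}\label{eq:lower}
 \log|\Theta(\tau_0)|\ge t-CL .
\end{equation}

Next we show that
\begin{equation}\label{eq:upper}
 |\Theta|\le n^C(e^V+e^{-n/2})\qquad\text{on }\partial Q_2 .
\end{equation}
A finite active branch $b$ is a leaf of the motion in use. Apply Lemma \ref{lem:laguerre}(a), taking for $b_1$ another branch or a function in a circle, with $n^{-C}\le|b-b_1|\le n^C$. This gives the first of the bounds
\[
 |v-b'|\le n^C|w-b|\bigl(1+\bigl|\log|w-b|\bigr|\bigr),\qquad
 |v|\le n^C(1+|w|)\log(2+|w|).
\]
The second follows in the same way from any two leaves bounded by $n^C$ and at distance at least $n^{-C}$. Each of our motions has two such leaves.

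On $Z_b$ with $b$ finite we have
\[
 \Theta=q'R_b-qR_b'-q^2(v-b'),\qquad |qR_b|\le n^Ce^V ,
\]
and we use the first bound. At all other points $|q|\,\|p,q\|\le e^V$, and we use \eqref{eq:Theta} and the second bound. In both cases the derivatives are controlled by \eqref{eq:logder} and \eqref{eq:crude}. The logarithmic factor is at most $3n$, unless the term containing it is less than $e^{-n/2}$. This proves \eqref{eq:upper}.

\medskip
\emph{Step 6: conclusion.} By \eqref{eq:upper}, Step 4 and \eqref{eq:right}, we have $\log|\Theta|\le t+CL$ on $\partial Q_2$, and $\log|\Theta|\le t_2+CL$ on its right side. The term $e^{-n/2}$ is harmless because $t_2\ge-2L^4$.

Since $\tau_0\in Q_1$, the right side of $Q_2$ has harmonic measure at least an absolute $c>0$ at $\tau_0$. The two-constants theorem for the function $H$ of Lemma \ref{lem:laguerre}(b), together with \eqref{eq:lower}, gives
\[
 t-CL\le t+CL-c\,(t-t_2).
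\]
So $t\le t_2+CL$, and \eqref{eq:t} finishes the proof.
\end{proof}

\subsection{Derivation of the Bounds}

We now give the proof of Theorem \ref{thm:main}.

\begin{proof}
We have $t_1-t_2=\kappa\varepsilon L/m$, and the constant in Proposition \ref{prop:local} does not depend on $\kappa$ or $E$. Fix $\kappa$ so large that $\kappa\varepsilon/m$ exceeds this constant at every point of $\Sigma$. Then the conclusions of Proposition \ref{prop:reduction} are impossible for large $n$. So for every compact $E\subset D$,
\begin{equation}\label{eq:nu}
 \nu(E)<\kappa|\Sigma|+k_0\qquad\text{for }n\ge n_0(E).
\end{equation}

Return to the original $f$, and let $p/q$ be a convergent. Then $\nu(E)$ counts the zeros in $E$ of
\[
 q\cdot\frac{h_0\,(qf-p)}{(z-a_0)^{k_0}} ,
\]
where both factors are holomorphic in $D\setminus\{\infty\}$.

The order of this function at $\infty$ is the degree of the next partial quotient. So \eqref{eq:nu} with $E=\{\infty\}$ bounds all but finitely many of these degrees. Every fraction with $\ord_\infty(f-p/q)>2\deg q$ is a convergent. This proves (a).

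The poles of $p/q$ and the finite zeros of $f-p/q$ are also counted by $\nu(E)$, with their multiplicities. This proves (b).

For (c), exhaust $D$ by compact sets. By (b) there is a subsequence along which the zeros of $q$ have at most $\kappa|\Sigma|+k_0$ limit points in $D$. Remove these points, the zeros of $h_0$, and $\infty$. On compact subsets of what remains, $\varphi$ is eventually harmonic. Hence $\varphi=O(L^3)$ there, by Lemma \ref{lem:global}(b). Since $\psi\le CL$ and
\[
 \log|h_0\,(f-p/q)|=\psi-\varphi-(2n-k_0)g,
\]
statement (c) follows.
\end{proof}

\section{Conclusions}\label{sec:4}

The bounded degree of Laguerre's polynomial $\Theta$ has consequences which do not depend on integrability. For every non-rational function in $\mathcal F$, the Pad\'e blocks and the number of spurious poles remain bounded, and \eqref{eq:Roth} holds with $\varepsilon=0$. The differential equation was used only to provide meromorphic continuation outside a finite set and the local form of the branches at the points of $K$. We have not computed $C_f$.

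The theorem does not cover non-real exponents or finite irregular singular points, and there is a concrete obstacle. Let $s_1,\dots,s_k$ be distinct zeros of the Chebyshev polynomial $T_n$, and take the weight $(1-s^2)^{-1/2}\prod_i(s-s_i)$ on $[-1,1]$. The polynomial $T_n(s)/\prod_i(s-s_i)$ has degree $n-k$ and is orthogonal to all polynomials of degree less than $n$. So $k$ zeros of the jump $f_+-f_-$ on $K$ can produce a partial quotient of degree greater than $k$, at an arbitrarily late stage.

With a non-real exponent or an irregular singularity, the jump can have infinitely many zeros on $K$, as $\sin(\log s)$ and $\sin(1/s)$ do on $(0,1)$. A proof of boundedness in those cases would have to exclude such coincidences. We leave this question open.

\end{document}
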